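\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}

\begin{document}

\title[Self-gravitating co-rotational Wave Maps]{Stable naked singularities and the sharp regularity threshold for self-gravitating co-rotational Wave Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider co-rotational Wave Maps into $S^2$ coupled to the Einstein equations in $2+1$ dimensions, with coupling constant $\kappa>0$. We show that all smooth, compactly supported, asymptotically flat data have a globally regular development if and only if $\kappa\geq\frac12$. For every $\kappa<\frac12$ there is an open set of smooth data leading to a naked singularity: a bubble collapses in finite proper time, the scalar curvature blows up, there are no trapped surfaces, and future null infinity is incomplete. We also determine the sharp mass threshold for this phenomenon. The proof rests on a wave equation for the Bogomolny defect of the coupled system, whose potential turns out to be positive and repulsive in the whole range $0<\kappa<\frac12$.
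\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Lorentzian manifold of dimension $2+1$, and let $U:M\to S^2\subset\R^3$. The Einstein--Wave Maps system with coupling constant $\kappa$ is
\begin{equation}\label{eq:EWM}
\mathrm{Ric}_{\alpha\beta}=\kappa\,\partial_\alpha U\cdot\partial_\beta U,\qquad \Box_gU=-(\partial^\alpha U\cdot\partial_\alpha U)\,U.
\end{equation}
It is energy critical. Taking the product of $M$ with a line gives a solution of the same system in $3+1$ dimensions, which describes a straight sigma model string. We consider \emph{co-rotational} solutions
\begin{equation}\label{eq:ansatz}
g=-N^2dt^2+a^{-2}dr^2+r^2d\theta^2,\qquad U=(\sin u\cos\theta,\ \sin u\sin\theta,\ \cos u),
\end{equation}
where $N,a,u$ are functions of $(t,r)$, with $N=a=1$ and $u=0$ on the axis $r=0$. Thus $t$ is proper time on the axis.

For $\kappa=0$ the metric is flat, and one obtains the co-rotational Wave Maps problem
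\begin{equation}\label{eq:flat}
-u_{tt}+u_{rr}+\frac1ru_r=\frac{\sin(2u)}{2r^2}.
\end{equation}
Singularities of \eqref{eq:flat} were observed numerically in \cite{BCT}, and Struwe \cite{Struwe} showed that they can only arise by the bubbling off of a harmonic map. Krieger, Schlag and Tataru \cite{KST}, and then Gao and Krieger \cite{GaoKr}, constructed solutions of limited regularity which concentrate at the scale $(T-t)^{1+\nu}$. The stability of these solutions for small $\nu$ is the subject of the work of Krieger and Miao \cite{KM}, which is our starting point. Stable blow up from smooth data was obtained by Rodnianski and Sterbenz \cite{RodSter} in high equivariance classes, and by Rapha\"el and Rodnianski \cite{RaRod} in all classes, see also \cite{Kim}. For \eqref{eq:flat} the concentration scale in this regime is
\begin{equation}\label{eq:RRrate}
(T-t)\,e^{-\sqrt{|\log(T-t)|}+O(1)}.
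\end{equation}
By now soliton resolution is known for \eqref{eq:flat} \cite{DKMM,JL}, and in the next equivariance class there are finite time bubble trees of any length \cite{KP}.

General relativity is one of the main reasons for studying critical Wave Maps, and so a basic stability question is whether the collapse survives when the map is allowed to curve spacetime. This is not a regular perturbation of \eqref{eq:flat}. However small the bubble becomes, its energy stays of unit size, and it changes the geometry outside of it by a definite amount. The known results for $\kappa>0$ go in the direction of regularity. Andersson, Gudapati and Szeftel \cite{AGS} proved global regularity for targets satisfying the Grillakis condition, which excludes the sphere; see also \cite{BCM} for cylindrically symmetric electrovacuum spacetimes and \cite{DG} for small data. To our knowledge, no singular solution of \eqref{eq:EWM} with smooth asymptotically flat data was known. In this paper we determine the values of $\kappa$, and the mass threshold, at which singularities appear, and we show that they are stable.

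To formulate the results, let $n=N^{-1}\partial_t$, and prescribe $(u,nu)=(u_0,p_0)$ at $t=0$. Here $u_0,p_0$ are smooth odd functions of $r$, and for large $r$ we require that $p_0=0$ and that $u_0$ be a constant multiple of $\pi$. The Hamiltonian constraint is the linear equation
\[
(a^2)'=-\kappa r\Big(p_0^2+a^2(u_0')^2+\frac{\sin^2u_0}{r^2}\Big),\qquad a(0)=1,
\]
and the momentum constraint then fixes the second fundamental form. We call the data \emph{admissible} if $a^2$ stays positive. In that case $a$ equals a constant $a_\infty\in(0,1]$ for large $r$, so that the spacetime is a flat cone there. Its \emph{deficit angle}
\[
\Theta=2\pi(1-a_\infty)\in[0,2\pi)
\]
plays the role of the total mass. We denote by $T\in(0,\infty]$ the proper length of the future part of the axis in the maximal globally hyperbolic development. We shall see in Section~\ref{sec:causal} that $T=\infty$ holds exactly when future null infinity is complete, and in this case we call the development \emph{globally regular}. If $T<\infty$, we write $r=\varrho(t)$ for the backward light cone of the endpoint of the axis.

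For $\kappa<\frac12$ the system has a static solution \cite{Clement,CG}, given by
\begin{equation}\label{eq:Q}
N=1,\qquad a=1-\kappa(1-\cos Q),\qquad r=2^{\kappa}\tan\tfrac Q2\,\big(\cos\tfrac Q2\big)^{2\kappa}.
\end{equation}
The last relation defines $Q=Q(r)\in[0,\pi)$. It satisfies $raQ'=\sin Q$ and $Q(1)=\frac\pi2$, and $\pi-Q\simeq r^{-1/(1-2\kappa)}$ for large $r$. The deficit angle of this soliton is $4\pi\kappa$. As in \cite{KM}, we write $\|\varepsilon\|_{H^l_{\R^2}}$ for the $H^l$-norm of the map $\varepsilon(r)e^{i\theta}$.

\begin{theorem}\label{thm:Main}
Let $0<\kappa<\frac12$. There is a set $\mathcal O$ of admissible data which is open with respect to $H^2_{\R^2}\times H^1_{\R^2}$, contains data with deficit angle arbitrarily close to $4\pi\kappa$, and has the following property. For all data in $\mathcal O$ we have $T<\infty$, and there is a smooth function $\lambda:[0,T)\to(0,\infty)$ such that the following holds as $t\to T$.
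\begin{enumerate}
\item[(i)] One soliton collapses: with a constant $C=C(\kappa)$,
\[
\sup_{r\leq\varrho(t)}\Big|u(t,r)-Q\Big(\frac r{\lambda(t)}\Big)\Big|\to0,\qquad \frac{T-t}{|\log(T-t)|^{C}}\leq\lambda(t)=o(T-t).
\]
\item[(ii)] Along the timelike curve $r=\lambda(t)$, which has finite length, the scalar curvature equals $(2\kappa+o(1))\lambda(t)^{-2}$. Moreover $a(t,\varrho(t))\to1-2\kappa$, so that the deficit angle concentrating at the singularity is exactly $4\pi\kappa$.
\item[(iii)] The singularity is naked. No orbit of the rotation group is trapped, every outgoing radial light ray reaches $r=\infty$, and future null infinity is incomplete.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:Reg}
Let $\kappa>0$. All admissible data with deficit angle $\Theta<4\pi\kappa$ have a globally regular development. In particular, if $\kappa\geq\frac12$, this holds for all admissible data.
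\end{theorem}

Thus gravity prevents blow up exactly when it is strong enough to destroy the soliton. For all weaker couplings, weak cosmic censorship fails on an open set of smooth co-rotational data.

\begin{remark}
The naked singularities of the spherically symmetric scalar field in $3+1$ dimensions \cite{Chr1} have data of finite regularity, and they are unstable in a class of rough data \cite{Chr2}. The vacuum examples of \cite{RSR} also have finite regularity. The data in Theorem~\ref{thm:Main} are $C^\infty$. However, our stability statement concerns only co-rotational perturbations, and we make no claim about general ones. Nor does the theorem contradict the censorship conjecture in $3+1$ dimensions, since a straight string is not asymptotically flat.
\end{remark}

\begin{remark}
The lower bound in (i) is much larger than \eqref{eq:RRrate}. Hence an arbitrarily weak coupling to gravity changes the stable blow up law. We do not determine the exact asymptotics of $\lambda(t)$.
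\end{remark}

\section{Outline of paper}

Section~\ref{sec:causal} contains the reduced equations and the causal structure of the maximal development. In Section~\ref{sec:conc} we show that a singularity can only form if the map approaches the south pole inside the backward light cone, which gives Theorem~\ref{thm:Reg}. This adapts the non-concentration arguments of \cite{CTZ,STZ,AGS}, with a multiplier which works on the entire sphere minus one point. The last step uses the main theorem of \cite{AGS}. Apart from the local theory, this is the only result we quote.

The rest of the paper proves Theorem~\ref{thm:Main}. We do not construct an approximate solution, and we do not linearize. Instead we work with the Bogomolny defect
\[
\psi=a\,u_r-\frac{\sin u}r,
\]
which vanishes on all solitons. In flat space, its linearization is the first order operator annihilating the resonance, which is used in \cite{RodSter,RaRod,KM}; the idea of estimating the energy of the conjugated equation comes from \cite{RodSter,RaRod}. In Section~\ref{sec:psi} we derive a wave equation for $\psi$. The gravitational contributions to its potential are as large as the others, but they combine into a quadratic polynomial in $\cos u$ with the right sign and monotonicity. In Section~\ref{sec:mod} we introduce the scale $\lambda$ and a quantity $b\simeq-\lambda'$. The speed $b$ is controlled through the exact conservation law for the mass, so that no cancellation has to be verified in a modulation equation. Section~\ref{sec:energy} contains the key energy estimate. There the metric produces terms of critical size and indefinite sign, and we absorb them by a truncated virial correction, a device familiar from \cite{Jendrej}. The bootstrap is closed in Section~\ref{sec:proof}.

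\section{The reduced equations and the causal structure}\label{sec:causal}

For the local theory and the existence of the maximal development we refer to \cite{CB}, and for the equivariant reduction to \cite{AGS}.

\subsection{Polar coordinates}
We use the orthonormal frame $n=N^{-1}\partial_t$, $e=a\partial_r$, and we set
\[
p=nu,\quad q=eu,\quad S=\frac{\sin u}r,\quad \fe=\tfrac12(p^2+q^2+S^2),\quad \Pi=\tfrac12(p^2+q^2-S^2),\quad dv=\frac{r\,dr}a.
\]
The $nn$, $ne$ and $ee$ components of the Einstein equations are
\begin{equation}\label{eq:Einstein}
ea=-\kappa r\fe,\qquad na=-\kappa rpq,\qquad \frac{eN}N=\frac{\kappa r}a\Pi,
\end{equation}
and the scalar curvature is $\kappa(q^2+S^2-p^2)$. The Wave Maps equation reads
\begin{equation}\label{eq:WM}
\partial_t\Big(\frac{rp}a\Big)=\partial_r(Nrq)-\frac NaS\cos u.
\end{equation}
We shall frequently use the identities
\begin{equation}\label{eq:comm}
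[n,e]=\frac{na}a\,e+\frac{eN}N\,n,\qquad nS=\frac{p\cos u}r,\qquad eS=\frac{q\cos u-aS}r.
\end{equation}
In terms of the frame, \eqref{eq:WM} and the relation $nq=ep+[n,e]u$ become
\begin{equation}\label{eq:pq}
np=eq+\frac{aq-S\cos u}r+\frac{eN}Nq+\frac{na}ap,\qquad nq=ep+\frac{na}aq+\frac{eN}Np.
\end{equation}
Computing $n(pq)$ from these equations, and using $\Pi\,ea/a=-\fe\,eN/N$, we get the virial identity
\begin{equation}\label{eq:virial}
\partial_t\Big(\frac{r^2pq}{a^2}\Big)=\partial_r\Big(\frac{r^2N}a\Pi\Big)-\frac{rN}ap^2.
\end{equation}
Finally, \eqref{eq:Einstein} and the inequalities $\fe\geq|qS|$, $\fe\geq|\Pi|$ give
\begin{equation}\label{eq:basic}
1-a=\kappa\int_0^r\fe\,dv\geq\kappa\int_0^{|u|}|\sin s|\,ds,\qquad a\leq N\leq a^{-1}.
\end{equation}

\subsection{Null coordinates}
Write $g=-\Omega^2d\xi\,d\eta+r^2d\theta^2$. We normalize the null coordinates so that $\eta=-\xi$ is the distance to the axis on the initial slice, and so that the axis is $\xi=\eta$. The quotient of the future development by the rotations is then a subset $\calQ$ of $\{\eta\geq|\xi|\}$ which contains the past of each of its points. Its axis is a segment $0\leq\xi<\xi_*$, with $\xi_*\leq\infty$. We have $a^2=|\nabla r|^2=-4\Omega^{-2}r_\xi r_\eta$, and the equations include the semilinear system
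\begin{equation}\label{eq:null}
\begin{gathered}
r_{\xi\eta}=\tfrac\kappa4\Omega^2rS^2,\qquad (\log\Omega)_{\xi\eta}=-\tfrac\kappa2\big(u_\xi u_\eta+\tfrac14\Omega^2S^2\big),\\
2ru_{\xi\eta}+r_\xi u_\eta+r_\eta u_\xi=-\tfrac12\Omega^2S\cos u.
\end{gathered}
\end{equation}
Set $\calA=(ru_\xi^2+rS^2)^{1/2}$ and $\calB=(ru_\eta^2+rS^2)^{1/2}$. In this section and the next, implicit constants may depend on $\kappa$ and $a_\infty$.

\begin{proposition}\label{prop:causal}
On $\calQ$ we have $a_\infty\leq a\leq1$ and $r_\eta\simeq-r_\xi\simeq\Omega\simeq1$, as well as
\begin{equation}\label{eq:AB}
\partial_\xi a\simeq\calA^2,\qquad-\partial_\eta a\simeq\calB^2,\qquad|\partial_\eta\calA|\lesssim\frac\calB r,\qquad|\partial_\xi\calB|\lesssim\frac\calA r.
\end{equation}
Moreover $\calQ=\{\eta\geq|\xi|,\ \xi<\xi_*\}$, and $\xi_*\simeq T$.
\end{proposition}

\begin{proof}
Consider a point in whose past $r_\xi<0<r_\eta$. In that region \eqref{eq:Einstein} gives
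\[
\partial_\xi a=\frac{\kappa r|r_\xi|}{2a}\big((p-q)^2+S^2\big),\qquad \partial_\eta a=-\frac{\kappa rr_\eta}{2a}\big((p+q)^2+S^2\big).
\]
Following the two null rays through the point back to the initial slice or to the axis, we find $a_\infty\leq a\leq1$. The first equation in \eqref{eq:null} now yields
\[
0\leq\partial_\xi\log r_\eta\leq2\partial_\xi\log a,\qquad 2\partial_\eta\log a\leq\partial_\eta\log|r_\xi|\leq0.
\]
Since $r_\eta=-r_\xi=a/2$ initially, and $r_\eta=-r_\xi$ on the axis, we get $r_\eta\simeq-r_\xi\simeq1$, and hence $\Omega\simeq1$. The constants are uniform, so the sign condition holds on all of $\calQ$ by continuity. This also proves the first two relations in \eqref{eq:AB}. The third follows from
\[
\partial_\eta(\sqrt r\,u_\xi)=-\frac{r_\xi u_\eta+\frac12\Omega^2S\cos u}{2\sqrt r},\qquad \partial_\eta(\sqrt r\,S)=\frac{2u_\eta\cos u-r_\eta S}{2\sqrt r},
\]
and the fourth is symmetric to it.

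A point with $\xi\geq\xi_*$ has the endpoint of the axis in its past, so it is not in $\calQ$. Conversely, let $P$ be a point off the axis whose causal past, with $P$ removed, lies in $\calQ$. On a small null rectangle with future vertex $P$ we have $r\simeq\eta-\xi\geq c>0$. By \eqref{eq:AB}, the integrals $\int\calA^2d\xi$ and $\int\calB^2d\eta$ are bounded there, and hence so are $\calA$ and $\calB$. By \eqref{eq:null}, the functions $r,\log\Omega,u$ are then bounded in $C^1$. The semilinear system therefore extends smoothly past $P$, and the constraints propagate. By maximality $P\in\calQ$. This gives the description of $\calQ$, and $\xi_*\simeq T$ because $\Omega\simeq1$.
\end{proof}

In particular no orbit is trapped, and $r\to\infty$ along each outgoing ray. Consider the incoming radial null geodesics starting on the cone $\xi=0$, with the affine parameter normalized so that $r$ initially decreases at unit rate. Since $\Omega\simeq-r_\xi\simeq1$, their affine length in $\calQ$ is $\simeq\min(\xi_*,\eta)$. It remains bounded as $\eta\to\infty$ if and only if $T<\infty$. This is the usual meaning of the incompleteness of future null infinity \cite{Chr3}.

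The integral curves of the spacelike vector field $\nabla r$ which start on the axis extend to $r=\infty$. So the form \eqref{eq:ansatz} is valid on $[0,T)\times[0,\infty)$. On each slice, $u$ is constant and $a=a_\infty$ for large $r$. If $T<\infty$, then $\varrho'=-Na$ and $\varrho(t)\simeq T-t$.

\section{Concentration at the singularity and the proof of Theorem~\ref{thm:Reg}}\label{sec:conc}

In this section we assume $T<\infty$. We first show that no energy stays in the self-similar region.

\begin{lemma}\label{lem:ext}
For each $0<c<1$ we have $\int_{c\varrho(t)}^{\varrho(t)}\fe\,dv\to0$ as $t\to T$.
\end{lemma}

\begin{proof}
Translate the null coordinates so that the endpoint of the axis is $(0,0)$. The function $a(\xi,0)$ increases to a limit as $\xi\to0$. Hence $\Phi(\xi_1)=\int_{\xi_1}^0\calA^2(\xi,0)\,d\xi\to0$ as $\xi_1\to0$.

Let $(\xi_0,\eta_0)$ be a point with $r=c\varrho(t)$, and let $\xi_1<\xi_0$. Then $\eta_0-\xi_0\gtrsim_c|\xi_0|$, so $r\gtrsim_c|\xi|$ on the rectangle $[\xi_1,\xi_0]\times[\eta_0,0]$. Put $E(\xi)=(\int_{\eta_0}^0\calB^2\,d\eta)^{1/2}$. On the rectangle, \eqref{eq:AB} gives
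\[
\calA(\xi,\eta)\leq\calA(\xi,0)+C|\eta_0|^{1/2}\frac{E(\xi)}{|\xi|}.
\]
Inserting this in the last inequality of \eqref{eq:AB}, and using $|\eta_0|\leq|\xi_0|$, we obtain
\[
E(\xi)\leq E(\xi_1)+C\Phi(\xi_1)^{1/2}+C\int_{\xi_1}^\xi\frac{|\eta_0|}{s^2}E(s)\,ds.
\]
By Gronwall's inequality, $E(\xi_0)\lesssim_cE(\xi_1)+\Phi(\xi_1)^{1/2}$. For fixed $\xi_1$ we have $E(\xi_1)\to0$ as $t\to T$, since $\eta_0\to0$. Hence $a(\xi_0,\eta_0)-a(\xi_0,0)\simeq E(\xi_0)^2\to0$. Thus $a(t,c\varrho(t))$ and $a(t,\varrho(t))$ have the same limit, and we conclude by \eqref{eq:basic}.
\end{proof}

We use the following result.

\begin{theorem}[\cite{AGS}]\label{thm:AGS}
Replace $S^2$ by a surface with metric $du^2+w(u)^2d\theta^2$, where $w$ is smooth and odd, $w'(0)=1$, $\int_0^\infty w=\infty$, and $w(s)+sw'(s)>0$ for $s>0$. Then the maximal development of smooth, compactly supported, asymptotically flat co-rotational data is regular and causally geodesically complete.
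\end{theorem}

\begin{proposition}\label{prop:pole}
If $T<\infty$, then $\limsup_{t\to T}\sup_{r\leq\varrho(t)}|u(t,r)|\geq\pi$.
\end{proposition}

\begin{proof}
Suppose that $|u|\leq u_*<\pi$ in the cone, for $t$ near $T$. Rescale by $(t,r)\mapsto(T+\tau t,\tau r)$ and let $\tau\to0$. Fix $r_0>0$ so small that $[-2,-1]\times[0,r_0]$ lies inside the rescaled cone. By Lemma~\ref{lem:ext} and the energy bound, $\int_0^{r_0}r^2\fe\,dr\to0$, uniformly for $t\in[-2,-1]$. Therefore any expression
\[
\partial_tP_0+\partial_rP_1,\qquad|P_0|+|P_1|\lesssim r^2\fe,
\]
tends to zero when integrated against a fixed function $\varphi\in C_c^\infty((-2,-1)\times[0,r_0))$. We apply this three times.

First, \eqref{eq:virial} gives
\begin{equation}\label{eq:kin}
\iint\varphi Np^2\,dv\,dt\to0.
\end{equation}

Next let $h=\tan(u/2)$, so that $|h|\lesssim|\sin u|=r|S|$ and $h'(u)=h/\sin u=(1+\cos u)^{-1}$. By \eqref{eq:WM},
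\begin{equation}\label{eq:mult}
\partial_t\Big(\frac{rph}a\Big)-\partial_r(Nrqh)=\frac{Nr}a\Big(\frac{p^2}{1+\cos u}-\frac{q^2+S^2}2-\frac{h^2}2(q^2-S^2)\Big).
\end{equation}

Finally let $I=\int_0^rr^2pq\,a^{-2}dr$ and $k=(\int_0^rp^2dv)^{1/2}$. Then $|I|\lesssim rk\lesssim r$, so $|h^2I/r|\lesssim r^2\fe$. By \eqref{eq:virial},
\[
\partial_t\Big(\frac{h^2I}r\Big)=\frac{Nr}ah^2\Pi+O\big(rS^2k^2+r|S||p|k\big).
\]
The integral of the error over $[0,r_1]$ is $O(k(t,r_1)^2)$. It is therefore negligible by \eqref{eq:kin}, and $\iint\varphi Nh^2\Pi\,dv\,dt\to0$.

Together with \eqref{eq:kin} and \eqref{eq:mult}, this shows that $\iint\varphi N\fe\,dv\,dt\to0$. By Lemma~\ref{lem:ext} there are then times $t_1$, arbitrarily close to $T$, at which $1-a(t_1,\varrho(t_1))$ is as small as we wish. The same holds for $1-a(t_1,r_1)$, with some $r_1>\varrho(t_1)$. By \eqref{eq:basic}, $u(t_1,\cdot)$ is small on $[0,r_1]$. So the data on $\{t=t_1,\ r\leq r_1\}$ extend to compactly supported admissible data with small deficit angle.

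Choose an increasing function $w$ as in Theorem~\ref{thm:AGS} with $w=\sin$ on $[-1,1]$, and consider the complete development of the new data for this target. The bound \eqref{eq:basic} holds there with $w$ in place of $\sin$, so $|u|\leq1$. Hence this development also solves \eqref{eq:EWM}. Since $r_1>\varrho(t_1)$, the domain of dependence of the ball $r\leq r_1$ contains a neighborhood of the axis point with proper time $T$. This contradicts the maximality of the original development.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Reg}]
If $\Theta<4\pi\kappa$, then \eqref{eq:basic} gives $\int_0^{|u|}|\sin s|\,ds\leq(1-a_\infty)/\kappa<2$. So $\sup|u|<\pi$, and $T=\infty$ by Proposition~\ref{prop:pole}. If $\kappa\geq\frac12$, then $\Theta<2\pi\leq4\pi\kappa$ for all admissible data.
\end{proof}

\section{The equation for the Bogomolny defect}\label{sec:psi}

From now on we fix $0<\kappa<\frac12$, and we assume that $u_0=\pi$ for large $r$. Let
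\[
\psi=q-S,\qquad z=1-\cos u,\qquad m(t,r)=\frac12\int_0^r(p^2+\psi^2)\,dv.
\]
Since $\fe=\frac12(p^2+\psi^2)+qS$, the equations \eqref{eq:Einstein} give
\begin{equation}\label{eq:mass}
a=1-\kappa z-\kappa m,\qquad\partial_tm=Nrp\psi.
\end{equation}
The excess mass $m(t,\infty)$ is conserved, and we assume that
\begin{equation}\label{eq:small}
m(t,\infty)<\epsilon^2
\end{equation}
for a small constant $\epsilon$. Then $a\geq\frac12(1-2\kappa)$. In what follows, implicit constants depend only on $\kappa$, unless we indicate otherwise.

Substitute $q=S+\psi$ in \eqref{eq:pq}, and use \eqref{eq:Einstein}, \eqref{eq:comm}. This gives the first order system
\begin{equation}\label{eq:system}
np=B\psi+F,\qquad n\psi=Ap+G,
\end{equation}
where
\begin{gather*}
A=e-\frac Wr,\qquad B=e+\frac{a+W}r,\qquad W=\cos u+\frac{\kappa\sin^2u}a,\\
F=\frac\kappa{2a}\Big((3\psi^2-p^2)\sin u+r\psi(\psi^2-p^2)\Big),\qquad G=\frac\kappa{2a}\Big(rp(p^2-\psi^2)-2p\psi\sin u\Big).
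\end{gather*}
We measure error terms by means of
\[
\sigma=|p|+|\psi|,\qquad\omega=\sigma|\sin u|+r\sigma^2+\frac mr,\qquad D=|n\psi|+|e\psi|+\frac{|\psi|}r.
\]
Directly from \eqref{eq:Einstein} and \eqref{eq:system}, we have
\begin{equation}\label{eq:rules}
\begin{gathered}
|na|+|eN|+|p\sin u|\lesssim\omega,\qquad|F|+|G|\lesssim\omega\sigma,\qquad|np|+\Big|ep-\frac Wrp\Big|\lesssim D+\omega\sigma,\\
eu=\frac{\sin u}r+\psi,\qquad ea=-\frac{\kappa\sin^2u}r+O(\omega),\qquad na=-\kappa p\sin u-\kappa rp\psi.
\end{gathered}
\end{equation}
Let $\Delta=e^2+\frac are$ be the Laplacian of the slice.

\begin{proposition}\label{prop:psi}
We have
\begin{equation}\label{eq:psi}
n^2\psi-\Delta\psi+\frac{V(z)}{r^2}\psi=f+\calR,\qquad V(z)=4-2(1-\kappa)z-\kappa(1-\kappa)z^2.
\end{equation}
Here $f=\Psi(u,a)\,r^{-1}p^2\sin u$, for a function $\Psi$ which is smooth for $a>0$ and periodic in $u$, and
\[
|\calR|\lesssim\omega D+\omega^2\sigma.
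\]
On $[0,2]$ the potential satisfies $V'<0$ and $V\geq4\kappa^2$.
\end{proposition}

\begin{proof}
By \eqref{eq:system} and \eqref{eq:comm},
\begin{equation}\label{eq:second}
n^2\psi=AB\psi+AF+\frac{na}a\,ep-\frac{nW}rp+\frac{eN}N\,np+nG.
\end{equation}
Call a term \emph{negligible} if it is $O(\omega D+\omega^2\sigma)$.

\emph{The linear part.} We have
\[
AB=\Delta-\frac{(a+W)^2-r\,e(a+W)}{r^2}.
\]
Note that $\partial_uW=O(\sin u)$ and $m\leq r\omega$. By \eqref{eq:mass} and \eqref{eq:rules}, we change the numerator only by $O(r\omega)$ if we replace $a$ by $1-\kappa z$ and $re$ by $z(2-z)\partial_z$. Such a change is negligible. After the replacement,
\[
W=\frac{1-(1-\kappa)z}{1-\kappa z},\qquad\partial_zW=-\frac{1-2\kappa}{(1-\kappa z)^2},\qquad W^2-z(2-z)\partial_zW=1.
\]
So the numerator becomes
\[
1+(1-\kappa z)^2+2\big(1-(1-\kappa)z\big)+\kappa z(2-z)=V(z).
\]
This function is decreasing on $[0,2]$, and $V(2)=4\kappa^2$.

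\emph{The other terms.} The derivatives of $F$ and $G$ with respect to $p$ and $\psi$ are $O(\omega)$. Also $\sigma^2|\psi|\leq\omega D$. Hence the last two terms in \eqref{eq:second} are negligible, by \eqref{eq:rules}. In the three remaining terms, expand the derivatives by the chain rule. Then use \eqref{eq:rules} to replace $ep$ by $Wp/r$ and $ea$ by $-\kappa r^{-1}\sin^2u$, and to express $eu$ and $na$. Up to negligible terms, we obtain a sum of smooth functions of $(u,a)$ multiplied by
\[
r^{-1}p^2\sin u,\qquad r^{-1}p\psi\sin u,\qquad r^{-1}\psi^2\sin u,\qquad p^2\psi,\qquad\psi^3.
\]
All of these except the first are $O(\omega|\psi|/r)$. The terms of the first kind constitute $f$.
\end{proof}

\section{The scale and the speed of the bubble}\label{sec:mod}

Write $\|\cdot\|$ for the norm of $L^2(dv)$. Suppose that $\lambda(t)$ is a smooth positive function with $u(t,\lambda(t))=\frac\pi2$, and define the scale invariant quantities
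\[
b=\lambda\,p(t,\lambda),\qquad\delta=b^2+\lambda\Big(\|Ap\|+\|e\psi\|+\Big\|\frac\psi r\Big\|\Big).
\]
In this section and the next we work under \eqref{eq:small} and the bootstrap assumption
\begin{equation}\label{eq:boot}
0<b\leq\epsilon^{1/2},\qquad\delta\leq Kb^2.
\end{equation}
The large constant $K$ will be fixed in Section~\ref{sec:proof}, and $\epsilon$ is chosen last. In particular $K^2\epsilon^{1/2}\ll1$. Implicit constants never depend on $K$ or $\epsilon$. When we estimate at a given time, we rescale so that $\lambda=1$ at that time.

Fix $\nu$ with $1<\nu<(1-2\kappa)^{-1}$, and put $\zeta(r)=(1+r)^{-\nu}$. That we can take $\nu>1$, so that $\zeta\in L^2(dv)$, is an effect of gravity. For $\kappa=0$ the scaling mode is only a resonance.

\begin{lemma}\label{lem:mod}
If $\lambda=1$, then
\begin{gather}
|u(r)-Q(r)|\lesssim m(t,\max(r,1))^{1/2}\leq\epsilon,\label{eq:close}\\
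|\psi|\lesssim\delta,\qquad|p|\lesssim b\zeta+\delta,\qquad p\simeq b\ \text{ on }[\tfrac12,1],\qquad b\lesssim\epsilon,\label{eq:point}\\
\omega\lesssim b\zeta+\delta,\qquad\|\omega\sigma\|\lesssim b^2,\qquad\delta\simeq b^2+\|D\|,\label{eq:omega}\\
\|rf\|\lesssim b^2,\qquad\|\omega D\|+\|\calR\|+\|r\,nf\|\lesssim b\|\zeta D\|+b^3.\label{eq:source}
\end{gather}
Moreover $-\lambda'\simeq b$.
\end{lemma}

\begin{proof}
Let $s=\log r$ and $H(u)=\sin u/(1-\kappa(1-\cos u))$. By \eqref{eq:mass},
\[
\partial_su=H(u)+O(r|\psi|+m),\qquad\partial_sQ=H(Q),
\]
and $u=Q$ at $s=0$. Since $H'(0)=1$ and $H'(\pi)<-1$, the difference satisfies
\[
\partial_s(u-Q)=\ell\,(u-Q)+O(r|\psi|+m),
\]
where $\ell$ is bounded. As long as $|u-Q|$ is small, $\ell\operatorname{sign}s\leq-\frac12$ for $|s|$ larger than a constant. We also have $\int_{-\infty}^s(r\psi)^2ds\lesssim m$. Integrating from $s=0$ in both directions, and using a continuity argument, we get \eqref{eq:close}.

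Let $Z$ solve $AZ=0$ with $Z(1)=1$, that is, $\partial_s\log Z=W/a$. By \eqref{eq:close} and \eqref{eq:mass}, we have $W/a\geq\frac12$ for small $r$ and $W/a\leq-\nu$ for large $r$. So $0<Z\lesssim\zeta$, and $Z(r)/Z(r')\lesssim e^{-\frac12|\log(r/r')|}$ whenever $r'$ lies between $1$ and $r$. Now
\[
p=bZ+\tilde p,\qquad\tilde p(r)=\int_1^r\frac{Z(r)}{Z(r')}\,\frac{r'Ap}a\,\frac{dr'}{r'}.
\]
Young's inequality gives $\|\tilde p/r\|+\|\tilde p\|_\infty\lesssim\|Ap\|$, and hence also $\|e\tilde p\|\lesssim\|Ap\|$. Furthermore $\|\psi\|_\infty^2\lesssim\|e\psi\|\,\|\psi/r\|$. This proves the first two bounds in \eqref{eq:point}. The third follows because $\delta\ll b$, and the fourth then follows from \eqref{eq:small}.

Consequently $\|\tilde p\|+\|\psi\|\lesssim\epsilon$. For $\phi=\tilde p$ and $\phi=\psi$ we infer
\[
\|r\phi^2\|_\infty\lesssim\|\phi\|\,\|e\phi\|\lesssim\epsilon\delta\leq b^2,\qquad\|\phi^2\|\leq\|\phi\|_\infty\|\phi\|\lesssim b^2.
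\]
So $r\sigma^2\lesssim b^2$, $m/r\lesssim b^2$ and $\|\sigma^2\|\lesssim b^2$. This gives $\omega\lesssim\sigma+b^2$, and with it the first two bounds in \eqref{eq:omega}. The third follows from $\|n\psi-Ap\|=\|G\|\lesssim b^2$.

Next, $\|rf\|\lesssim\|\sigma^2\|\lesssim b^2$. By \eqref{eq:rules},
\[
|r\,nf|\lesssim\sigma^3+\omega\sigma^2+\omega D+\omega^2\sigma.
\]
Since $\sigma+\omega\lesssim b$, the terms which do not contain $D$ have norm $O(b^3)$. Also $\|\omega D\|\lesssim b\|\zeta D\|+\delta^2$, and $\delta^2\leq K^2b^4\leq b^3$. This proves \eqref{eq:source}.

Finally, differentiating $u(t,\lambda(t))=\frac\pi2$ gives $\lambda'=-Na\,b/(1+\lambda\psi)$, with the right side evaluated at $r=\lambda$.
\end{proof}

We have no pointwise control of $b'$, so we replace $b$ by a localized mass. Let $\chi_0$ be a smooth cutoff with $0\leq\chi_0\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a constant $R\geq1$ define $\beta_R>0$ by
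\[
\beta_R^2=\int_0^\infty\chi_0\Big(\frac r{R\lambda}\Big)\partial_rm\,dr=\frac12\int\chi_0\Big(\frac r{R\lambda}\Big)(p^2+\psi^2)\,dv.
\]

\begin{lemma}\label{lem:beta}
If $1\leq R\leq b^{-1/2}$, then, with constants independent of $R$,
\[
\beta_R\simeq b,\qquad|\lambda\beta_R'|\lesssim\big(KR^{1-\nu}+K^2Rb\big)\,b\,\beta_R.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:point} we have $b^2\lesssim\beta_R^2\lesssim b^2+R^2\delta^2\lesssim b^2$. By \eqref{eq:mass},
\[
\frac d{dt}\beta_R^2=-\int\partial_r\chi_0\Big(\frac r{R\lambda}\Big)Nrp\psi\,dr+\int\partial_t\chi_0\Big(\frac r{R\lambda}\Big)\partial_rm\,dr.
\]
For $\lambda=1$ both integrands are supported in $[R,2R]$. By \eqref{eq:point}, the right side is bounded by a constant times
\[
R(bR^{-\nu}+\delta)\delta+bR^2(b^2R^{-2\nu}+\delta^2)\lesssim b^3\big(KR^{1-\nu}+K^2Rb\big).\qedhere
\]
\end{proof}

We write $\beta=\beta_R$, where $R$ will be fixed in terms of $K$. Given any $\gamma_0\in(0,1)$, we can choose $R$ large, and then $\epsilon$ small, so that
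\begin{equation}\label{eq:slow}
|\lambda\beta'|\leq\gamma_0\,b\,\beta.
\end{equation}

\section{Key energy estimates}\label{sec:energy}

We shall use the following rules, which come from $dv=r\,dr/a$ and \eqref{eq:comm}:
\begin{equation}\label{eq:ibp}
\begin{gathered}
\frac d{dt}\int\phi\,dv=\int N\Big(n\phi-\frac{na}a\phi\Big)dv,\qquad\int N\Big(e\phi+\frac ar\phi\Big)dv=-\int(eN)\,\phi\,dv,\\
n(e\psi)=e(n\psi)+O(\omega D).
\end{gathered}
\end{equation}
There are no boundary terms in the computations below, since $\psi$ is smooth, compactly supported, and $O(r^2)$ at the axis.

The source $f$ in \eqref{eq:psi} has size $b^2$, which is too large to be treated as an error. Its time derivative is smaller, so we include it in the energy:
\[
\calH=\int\Big(\frac12(n\psi)^2+\frac12(e\psi)^2+\frac V{2r^2}\psi^2-f\psi\Big)dv.
\]

\begin{lemma}\label{lem:H}
If $\lambda=1$, then $|\calH'|\lesssim b\,\delta\,\|\zeta D\|+b^3\delta$.
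\end{lemma}

\begin{proof}
By \eqref{eq:psi}, \eqref{eq:ibp} and the bound $|nV|\lesssim\omega$,
\[
\calH'=\int N\big(\calR\,n\psi-\psi\,nf\big)\,dv+O\Big(\int\omega\big(D^2+|f\psi|\big)\,dv\Big).
\]
Now apply \eqref{eq:omega} and \eqref{eq:source}.
\end{proof}

The term $b\delta\|\zeta D\|$ is as large as the gain coming from the shrinking of $\lambda$. It is, however, localized, and we can absorb it by using the repulsivity of $V$. Let $\vartheta=\frac14(1-2\kappa)$. For a smooth compactly supported cutoff $0\leq\chi\leq1$, equal to $1$ near the origin, set
\[
\calJ=\int\chi\Big(\frac r\lambda\Big)\,n\psi\,\big(r\,e\psi+\vartheta\psi\big)\,dv.
\]

\begin{lemma}\label{lem:J}
If $\lambda=1$, then $|\calJ|\leq C_\chi\delta^2$ and
\[
\calJ'\leq-c\int\chi D^2\,dv+C\|r\chi'\|_\infty\,\delta^2+C_\chi b^2\delta.
\]
The constants $c,C>0$ do not depend on $\chi$.
\end{lemma}

\begin{proof}
The first bound is clear. Put $X=n\psi$ and differentiate $\calJ$, using \eqref{eq:psi} and \eqref{eq:ibp}. The terms containing $\partial_t\chi$, $na$, $eN$, $f$ or $\calR$ are bounded by $C_\chi(b\delta^2+b^2\delta)\leq C_\chi b^2\delta$, in view of Lemma~\ref{lem:mod}. What remains is
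\[
\int N\chi\Big[\Big(\Delta\psi-\frac V{r^2}\psi\Big)\big(r\,e\psi+\vartheta\psi\big)+X\big(r\,eX+\vartheta X\big)\Big]dv.
\]
We integrate by parts, noting that $dv=r\,dx$ and $e=\partial_x$ in terms of arclength $x$, and that $\Delta\psi=r^{-1}e(r\,e\psi)$. A derivative falling on $N$ gives an error $C_\chi b\delta^2$, and a derivative falling on $\chi$ gives an error $C\|r\chi'\|_\infty\delta^2$. The other terms are
\[
-\int N\chi\Big[(a-\vartheta)X^2+\vartheta(e\psi)^2+\Big(\vartheta V-\frac12r\,eV\Big)\frac{\psi^2}{r^2}\Big]dv.
\]
Here $a-\vartheta\geq\vartheta$ and $V\geq4\kappa^2$. Finally, since $V'<0$,
\[
r\,eV=V'(z)\sin u\,(\sin u+r\psi)\leq Cr|\psi|\leq C_\chi\delta
\]
on the support of $\chi$. This contributes at most $C_\chi\delta^3\leq C_\chi b^2\delta$.
\end{proof}

\begin{proposition}\label{prop:G}
There are constants $c_1,C_1>0$, depending only on $\kappa$, with the following property. If \eqref{eq:boot} and \eqref{eq:slow} hold and $\epsilon$ is small enough, then there is a differentiable function $\calG(t)\simeq\delta(t)^2$ such that
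\[
\lambda\calG'\leq-c_1b\,\calG+C_1b^5.
\]
\end{proposition}

\begin{proof}
Let $\alpha>0$ be small, and set $\calF=\calH+\Gamma\beta\lambda^{-1}\calJ$, where $\Gamma$ is a large constant. Rescale so that $\lambda=1$. By Lemma~\ref{lem:H},
\[
\calH'\leq\alpha b\delta^2+C\alpha^{-1}b\int\chi D^2dv+C\alpha^{-1}\|(1-\chi)\zeta^2\|_\infty\,b\delta^2+Cb^3\delta.
\]
By Lemma~\ref{lem:J}, \eqref{eq:slow} and $\beta\simeq b\simeq-\lambda'$,
\[
\big(\beta\lambda^{-1}\calJ\big)'\leq-cb\int\chi D^2dv+C\|r\chi'\|_\infty\,b\delta^2+C_\chi b^3\delta.
\]
First choose $\Gamma=\Gamma(\alpha)$ so that the two integrals combine with a negative sign. Then choose $\chi$ equal to $1$ on a long interval and decreasing slowly in $\log r$, so that $\alpha^{-1}\|(1-\chi)\zeta^2\|_\infty$ and $\Gamma\|r\chi'\|_\infty$ are much smaller than $\alpha$. Undoing the rescaling, we obtain
\begin{equation}\label{eq:F}
\lambda^3\calF'\leq3\alpha\,b\,\delta^2+C_\alpha b^5.
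\end{equation}

For $\lambda=1$ we have $|\int f\psi\,dv|\lesssim b^2\delta$, and $\Gamma\beta|\calJ|\leq C_\alpha\epsilon\delta^2$. In view of \eqref{eq:omega} and $V\geq4\kappa^2$, there is then a constant $C_0$ such that
\[
\calG=\lambda^2\calF+C_0\beta^4\simeq\delta^2.
\]
Neither $C_0$ nor the implicit constants depend on $\alpha$, provided $\epsilon$ is small. By \eqref{eq:F} and \eqref{eq:slow},
\[
\lambda\calG'\leq2\lambda'\calG+3\alpha b\delta^2+C_\alpha'b^5.
\]
Since $\lambda'\leq-cb$, it suffices to fix $\alpha$ small enough in terms of $\kappa$.
\end{proof}

\section{Closing of the bootstrap and the proof of Theorem~\ref{thm:Main}}\label{sec:proof}

\subsection{The set of data}
Let $\mathcal O$ be the set of admissible data with $u_0=\pi$ for large $r$ which satisfy \eqref{eq:small}, and for which there is $\lambda_0>0$ with $u_0(\lambda_0)=\frac\pi2$ and
\begin{equation}\label{eq:data}
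0<b(0)<\epsilon^{1/2},\qquad\delta(0)<K_0\,b(0)^2.
\end{equation}
The constant $K_0=K_0(\kappa)$ is specified in the next paragraph. At $\lambda_0$ we have $\lambda_0q=1+O(\delta)$, so $u_0$ crosses $\frac\pi2$ transversally. Hence $\lambda_0$ can be chosen to depend continuously on the data in $H^2_{\R^2}\times H^1_{\R^2}$, and so do $a$, $m(0,\infty)$, $b(0)$ and $\delta(0)$. Therefore $\mathcal O$ is open.

To see that $\mathcal O$ is not empty, take first $u_0=Q$ and $p_0=b_0\,rQ'$, with $b_0>0$ small. In the static geometry \eqref{eq:Q} we have $A(rQ')=0$, and $rQ'\in L^2(dv)$. For the actual data, \eqref{eq:mass} gives $\psi=-\kappa mQ'$. The equation $m'=r(p_0^2+\psi^2)/2a$ then yields
\[
m\lesssim b_0^2\min(r^2,1),\qquad m'\lesssim b_0^2\min(r,r^{-1}).
\]
It follows that $\|e\psi\|+\|\psi/r\|\lesssim b_0^2$ and $\|Ap_0\|\lesssim b_0^3$, while $b(0)\simeq b_0$. So $\delta(0)\leq\frac12K_0b(0)^2$ for a suitable $K_0(\kappa)$. Now cut off $\pi-u_0$ and $p_0$ smoothly at a radius $L$. This changes all these quantities by $o(1)$ as $L\to\infty$. For $b_0\ll\epsilon$ and $L$ large we obtain data in $\mathcal O$. Their deficit angle is $4\pi\kappa+2\pi\kappa\,m(0,\infty)=4\pi\kappa+O(b_0^2)$.

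\subsection{The bootstrap}
Take data in $\mathcal O$. As long as \eqref{eq:boot} holds, $u$ crosses $\frac\pi2$ transversally at $\lambda(t)$. So $\lambda$ continues smoothly, by the implicit function theorem.

Choose $\gamma_0\leq c_1/8$ in \eqref{eq:slow}, and so small that $|\beta'/\beta|\leq\frac12|\lambda'/\lambda|$. By Proposition~\ref{prop:G},
\[
\lambda\frac d{dt}\frac\calG{\beta^4}\leq b\Big(-\frac{c_1}2\,\frac\calG{\beta^4}+C\Big).
\]
Hence $\calG/\beta^4$ never exceeds the larger of its initial value and $2C/c_1$. That is,
\[
\delta\leq C_2(1+K_0)\,b^2,
\]
where $C_2$ depends only on $\kappa$. We now fix $K=2C_2(1+K_0)$, then $R$, and finally $\epsilon$. This improves the second bound in \eqref{eq:boot}. The upper bound on $b$ is improved by \eqref{eq:point}. Since $\lambda$ is decreasing, the choice of $\gamma_0$ gives
\begin{equation}\label{eq:lower}
b(t')\gtrsim b(t)\Big(\frac{\lambda(t')}{\lambda(t)}\Big)^{1/2},\qquad t'\geq t.
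\end{equation}
On a compact subinterval of $[0,T)$ the scale $\lambda$ is bounded from below, because $u$ is continuous and vanishes on the axis. So $b$ stays positive as well. We conclude that \eqref{eq:boot} holds on all of $[0,T)$.

\subsection{Collapse}
By \eqref{eq:lower} and $-\lambda'\simeq b$, the function $\sqrt{\lambda(t')}$ decreases for $t'\geq t$ at a rate $\gtrsim b(t)/\sqrt{\lambda(t)}$. It stays positive on $[0,T)$. Therefore $T<\infty$, and
\begin{equation}\label{eq:time}
T-t\lesssim\frac{\lambda(t)}{b(t)}.
\end{equation}
Part (iii) of the theorem now follows from Section~\ref{sec:causal}.

If $\lambda$ had a positive limit, then \eqref{eq:close} would give $|u|\lesssim\epsilon$ in the cone for $t$ near $T$. This contradicts Proposition~\ref{prop:pole}. So $\lambda\to0$, and hence $\lambda\lesssim\epsilon(T-t)$. The annulus $\frac12\lambda\leq r\leq\lambda$ therefore lies inside the cone, and by \eqref{eq:close} its energy is bounded from below. Lemma~\ref{lem:ext} forces $\lambda=o(T-t)$, and then $b\to0$ by \eqref{eq:time}.

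Since $\varrho/\lambda\lesssim1/b$, the bounds \eqref{eq:point} give
\[
m(t,\varrho(t))\lesssim b^2+b^{-2}\delta^2\lesssim K^2b^2\to0.
\]
By \eqref{eq:close} we get $\sup_{r\leq\varrho}|u-Q(r/\lambda)|\to0$. In particular $u(t,\varrho(t))\to\pi$, and so $a(t,\varrho(t))\to1-2\kappa$ by \eqref{eq:mass}. At $r=\lambda$ we have $\lambda S=1$, $\lambda q=1+O(\delta)$ and $\lambda p=b$. So the scalar curvature $\kappa(q^2+S^2-p^2)$ equals $(2\kappa+o(1))\lambda^{-2}$ there. The curve $r=\lambda(t)$ is timelike because $|\lambda'|\lesssim\epsilon$, and it has finite length because $N\simeq1$. This proves (ii).

It remains to prove the lower bound on $\lambda$ in (i). Let $\gamma=\frac12\min(1,\nu-1)$, and let $M$ be a large constant depending on $\kappa$. Let $t$ be close to $T$, and put $b_1=b(t)$. Since $b\to0$, there is an interval $J\subset[0,t]$ on which $b_1\leq b\leq Mb_1$, and at whose endpoints $b$ takes the values $Mb_1$ and $b_1$. On $J$ we apply Lemma~\ref{lem:beta} with $R=(Mb_1)^{-1/2}$, and obtain
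\[
|\beta_R'/\beta_R|\lesssim_{K,M}b_1^\gamma\,|\lambda'/\lambda|.
\]
If $M$ is large enough, then $\beta_R\simeq b$ decreases by at least a factor $2$ across $J$. Hence $\log(\lambda(0)/\lambda(t))\gtrsim b(t)^{-\gamma}$. Together with \eqref{eq:time} this gives
\[
T-t\lesssim\lambda(t)\,|\log\lambda(t)|^{1/\gamma}.
\]
It follows that $\lambda(t)\geq(T-t)|\log(T-t)|^{-C}$ for $t$ near $T$, with any $C>1/\gamma$. This completes the proof of Theorem~\ref{thm:Main}.\qed

\begin{thebibliography}{99}

\bibitem{AGS} L. Andersson, N. Gudapati, and J. Szeftel. Global regularity for the $2+1$ dimensional equivariant Einstein-wave map system. \emph{Ann. PDE}, 3:Art.~13, 2017.

\bibitem{BCM} B. Berger, P. Chru\'sciel, and V. Moncrief. On ``asymptotically flat'' space-times with $G_2$-invariant Cauchy surfaces. \emph{Ann. Physics}, 237:322--354, 1995.

\bibitem{BCT} P. Bizo\'n, T. Chmaj, and Z. Tabor. Formation of singularities for equivariant $(2+1)$-dimensional wave maps into the 2-sphere. \emph{Nonlinearity}, 14:1041--1053, 2001.

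\bibitem{CB} Y. Choquet-Bruhat. \emph{General relativity and the Einstein equations}. Oxford University Press, 2009.

\bibitem{Chr1} D. Christodoulou. Examples of naked singularity formation in the gravitational collapse of a scalar field. \emph{Ann. of Math.}, 140:607--653, 1994.

\bibitem{Chr2} D. Christodoulou. The instability of naked singularities in the gravitational collapse of a scalar field. \emph{Ann. of Math.}, 149:183--217, 1999.

\bibitem{Chr3} D. Christodoulou. On the global initial value problem and the issue of singularities. \emph{Classical Quantum Gravity}, 16:A23--A35, 1999.

\bibitem{CTZ} D. Christodoulou and A. S. Tahvildar-Zadeh. On the regularity of spherically symmetric wave maps. \emph{Comm. Pure Appl. Math.}, 46:1041--1091, 1993.

\bibitem{Clement} G. Cl\'ement. Field-theoretic extended particles in two space dimensions. \emph{Nuclear Phys. B}, 114:437--448, 1976.

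\bibitem{CG} A. Comtet and G. W. Gibbons. Bogomol'nyi bounds for cosmic strings. \emph{Nuclear Phys. B}, 299:719--733, 1988.

\bibitem{DG} B. Dodson and N. Gudapati. On scattering for small data of $2+1$ dimensional equivariant Einstein-wave map system. \emph{Ann. Henri Poincar\'e}, 18, 2017.

\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, and F. Merle. Soliton resolution for critical co-rotational wave maps and radial cubic wave equation. \emph{Comm. Math. Phys.}, 391:779--871, 2022.

\bibitem{GaoKr} C. Gao and J. Krieger. Optimal polynomial blow up range for critical wave maps. \emph{Commun. Pure Appl. Anal.}, 14:1705--1741, 2015.

\bibitem{Jendrej} J. Jendrej. Construction of two-bubble solutions for energy-critical wave equations. \emph{Amer. J. Math.}, 141:55--118, 2019.

\bibitem{JL} J. Jendrej and A. Lawrie. Soliton resolution for energy-critical wave maps in the equivariant case. \emph{J. Amer. Math. Soc.}, 38:783--875, 2025.

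\bibitem{Kim} K. Kim. Sharp universal rate for stable blow-up of corotational wave maps. arXiv:2202.11150.

\bibitem{KM} J. Krieger and S. Miao. On the stability of blowup solutions for the critical corotational wave-map problem. \emph{Duke Math. J.}, 169:435--532, 2020.

\bibitem{KP} J. Krieger and J. M. Palacios. Long finite time bubble trees for two co-rotational wave maps. arXiv:2602.22825.

\bibitem{KST} J. Krieger, W. Schlag, and D. Tataru. Renormalization and blow up for charge one equivariant critical wave maps. \emph{Invent. Math.}, 171:543--615, 2008.

\bibitem{RaRod} P. Rapha\"el and I. Rodnianski. Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang-Mills problems. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 115:1--122, 2012.

\bibitem{RSR} I. Rodnianski and Y. Shlapentokh-Rothman. Naked singularities for the Einstein vacuum equations: the exterior solution. \emph{Ann. of Math.}, 198:231--391, 2023.

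\bibitem{RodSter} I. Rodnianski and J. Sterbenz. On the formation of singularities in the critical $O(3)$ $\sigma$-model. \emph{Ann. of Math.}, 172:187--242, 2010.

\bibitem{STZ} J. Shatah and A. S. Tahvildar-Zadeh. Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds. \emph{Comm. Pure Appl. Math.}, 45:947--971, 1992.

\bibitem{Struwe} M. Struwe. Equivariant wave maps in two space dimensions. \emph{Comm. Pure Appl. Math.}, 56:815--823, 2003.

\end{thebibliography}

\end{document}
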